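# Isomorphisms, roots and normal bases of finite fields in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas algorithm that computes an isomorphism between any two given degree-$n$ extensions of $\mathbb F_q$ in expected time $n^{1+\varepsilon}(\log q)^{O(1)}$. The best bound previously proved for all $n$ was quadratic in $n$. No hypothesis on $n$ or $q$ and no conjecture is used. The main step is a closed formula for preimages under the Lang map of an elliptic curve. As consequences, we find a root in $\mathbb F_{q^n}$ of a degree-$m$ polynomial over $\mathbb F_q$ in time almost linear in $m+n$, and we find, test and convert normal bases in time almost linear in $n$.

## 1. Introduction

Let $F=\mathbb F_q$, with $q=p^w$, be given as a quotient of $\mathbb F_p[z]$. Let $f\in F[X]$ be monic and irreducible of degree $n$. Put $K=F[X]/(f)$, let $\alpha$ be the class of $X$, and let $\sigma(a)=a^q$. Elements of $K$ are written in the power basis of $\alpha$.

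Doliskani and Schost [DS] showed, for $q=p$, that a square root in $K$ costs $O(\log n)$ modular compositions and $O(\log q)$ multiplications in $K$. With the modular composition of Kedlaya and Umans [KU], this is almost linear in $n$. For an equation of degree $m$, general root-finding methods work in an algebra of dimension $mn$ over $F$, even when the equation has its coefficients in $F$.

The central case is $m=n$. Finding a root of $f$ in a second field $F[X]/(g)$ of degree $n$ is the *isomorphism problem* for finite fields. We show that, after a precomputation depending only on $F$ and $n$, this problem can be solved within the square-root bound, up to logarithmic factors. The precomputation is also almost linear in $n$.

### Previous results

**Isomorphisms.**

- Lenstra [L] gave a deterministic polynomial-time algorithm, and Allombert [A] a faster randomized variant.
- The root-finding algorithm of Kaltofen and Shoup [KS97], combined with [KU], takes $n^{2+o(1)}(\log q)^{1+o(1)}+n^{1+o(1)}(\log q)^{2+o(1)}$ bit operations.
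- Narayanan [N] used elliptic curves to obtain a bound that is subquadratic when $n$ has no large prime factor. It remains quadratic in the worst case, for instance for primes $n\nmid q(q-1)$. He identified the computation of preimages under the Lang map as the obstacle to an almost linear algorithm, and left it as an open problem.
- Brieulle, De Feo, Doliskani, Flori and Schost [BDDFS] reviewed and improved the known methods. Their Kummer-type algorithms are subquadratic for favourable pairs $(q,n)$.
- The cyclotomic method of Pinch and Rains, as analysed in [BDDFS], is subquadratic *heuristically*. For prime $n$ this requires a small auxiliary prime congruent to $1$ modulo $n$. The standard bound for the least such prime is quadratic in $n$ even under the generalized Riemann hypothesis.

By contrast, Couveignes and Lercier [CL13] showed that *some* field of degree $n$ can be constructed in $n^{1+o(1)}(\log q)^{5+o(1)}$ bit operations.

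**Normal bases.** An element $a\in K$ is *normal* if $a,\sigma a,\dots,\sigma^{n-1}a$ is an $F$-basis of $K$. Von zur Gathen and Giesbrecht [GGi] find and test normal elements in essentially quadratic time. Kaltofen and Shoup [KS98] gave subquadratic algorithms for these tasks and for basis conversion, and [KU] improved them. These algorithms handle matrices of size $\sqrt n\times n$, so their exponent is at least $3/2$. See [GJS] for a 2026 account.

### New results

Throughout, $\varepsilon>0$ is arbitrary and fixed. Algorithms are Las Vegas, and running times are expected values for the worst input.

**Theorem 1 (isomorphisms).** *Given monic irreducible $f,g\in F[X]$ of degree $n$, one can compute a root of $f$ in $F[X]/(g)$ in*
$$O\big(n^{1+\varepsilon}(\log q)^{5+\varepsilon}\big)$$
*bit operations. Apart from a precomputation that depends only on $F$ and $n$, the cost is $O(n^{1+\varepsilon}(\log q)^{2+\varepsilon})$ bit operations, or $O(n^{1.69}+n^{1+\varepsilon}\log q)$ arithmetic operations in $F$.*

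The root defines an isomorphism, which is evaluated by one modular composition. Thus two arbitrary models of $\mathbb F_{q^n}$ can be identified within the Couveignes–Lercier bound for constructing one.

**Theorem 2 (roots and embeddings).** *Given $K$ and $H\in F[Y]$ of degree $m\ge1$, one can decide whether $H$ has a root in $K$, and find one if so, in $O((m+n)^{1+\varepsilon}(\log q)^{5+\varepsilon})$ bit operations.*

**Theorem 3 (normal bases).** *After the precomputation of Theorem 1, each of the following tasks takes $O(n^{1+\varepsilon}(\log q)^{2+\varepsilon})$ bit operations.*

1. *Given $a\in K$ and $\gamma_0,\dots,\gamma_{n-1}\in F$, compute $\sum_i\gamma_i\sigma^i(a)$.*
2. *Given $a\in K$ and a linear form $\lambda:K\to F$, compute $\lambda(\sigma^ia)$ for all $0\le i<n$.*
3. *Decide whether a given $a\in K$ is normal.*
4. *Given $b\in K$ and a normal $a$, compute the coordinates of $b$ in the basis $(\sigma^ia)_i$.*
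5. *Find a normal element.*

Tasks 1 and 4 convert in both directions between the power basis and any normal basis.

**Theorem 4 (small characteristic).** *The problem of Theorem 1 can be solved in $O((n\log q)^{1+\varepsilon}(\log p)^4)$ bit operations, including all precomputation.*

For bounded $p$, this is almost linear in the length of the input.

We do not improve deterministic bounds or the exponent of general polynomial factorization. When $\log p$ exceeds roughly $n^{1/4}$, our bound for the precomputation can exceed the cost of the quadratic algorithm.

### The idea

Following [CL09, CL13, N], take an elliptic curve $E/F$ with a rational point $T$ of order $n$, and let $\pi$ be its Frobenius endomorphism. A suitably normalized solution of
$$\pi P-P=T$$
is unique up to Galois conjugacy, and its abscissa generates the extension of degree $n$. Solving this equation in each of two fields therefore matches them. Solving it by general root finding takes quadratic time.

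We write down a solution instead. Let $\#E(F)=q+1-t=nc$. For any $R\in E(K)$, the point
$$P_0=(t-1)R-\pi R-c\sum_{i=0}^{n-1} i\,\pi^iR$$
satisfies $\pi P_0-P_0=c\operatorname{Tr}(R)$. For a suitable curve and a random $R$, the right side is a random multiple of $T$. The sum is Kolyvagin's derivative operator [Ko] applied to $R$, and it can be evaluated with $O(\log n)$ modular compositions.

## 2. Standard tools

We write $\tilde O(n)$ for $n(\log 2n)^{O(1)}$. For polynomials of degree $O(n)$, multiplication, division, extended gcd, rational reconstruction and evaluation at $O(n)$ points take $\tilde O(n)$ operations in $F$ [GG]. Basic facts on elliptic curves are in [Si]. Curves are given by general Weierstrass equations, so every characteristic is allowed.

*Modular composition* computes $r(u)\bmod f$ from polynomials $r,u,f$ of degree at most $n$. *Power projection* computes $\lambda(u^i)$ for $i<2n$, given $u\in F[X]/(f)$ and a linear form $\lambda$. Both take $O((n\log q)^{1+\varepsilon})$ bit operations [KU]. Both can also be done in $O(n^{(\omega+1)/2})$ operations in $F$, where $2<\omega<2.38$ is a feasible exponent for matrix multiplication [BK, Sh].

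Call a computation **fast** if it uses, in expectation,

- $(\log 2n)^{O(1)}$ modular compositions and power projections in degree at most $n$, and
- $\tilde O(n)\log q$ further operations in $F$.

A fast computation takes $O(n^{1+\varepsilon}(\log q)^{2+\varepsilon})$ bit operations, or $O(n^{1.69}+n^{1+\varepsilon}\log q)$ operations in $F$. The integer arithmetic in our algorithms is negligible.

We compute Frobenius powers as in [GS]. The element $\sigma\alpha$ costs $O(\log q)$ multiplications. If $\sigma^i\alpha$ is known and $a=r(\alpha)$, then $\sigma^ia=r(\sigma^i\alpha)$ costs one modular composition. In particular, $\sigma^{i+j}\alpha$ is obtained from $\sigma^i\alpha$ and $\sigma^j\alpha$. By doubling, $\sigma^ka$ and $\sum_{i<k}\sigma^ia$ then cost $O(\log k)$ compositions.

The next two lemmas are known. We include proofs for completeness.

**Lemma 5** ([KS97]; see also [DS]). *There is a fast algorithm that decides whether a monic separable quadratic $W\in K[Y]$ splits over $K$, and if so finds its roots.*

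*Proof.* Let $A=K[Y]/(W)$, let $y$ be the class of $Y$, and write $\sigma$ also for the $q$-th power map of $A$. Given $\sigma^i\alpha$ and $\sigma^iy$, we can apply $\sigma^i$ to an element of $A$ with two compositions and $O(1)$ multiplications. So doubling works in $A$.

The polynomial $W$ splits if and only if $\sigma^ny=y$. In that case $A\cong K\times K$. For uniformly random $r\in A$, the element $\tau=\sum_{i<n}\sigma^ir$ corresponds to a uniformly random pair $(e_1,e_2)\in F\times F$.

With probability at least $1/2$ we have $e_1\ne e_2$, that is, $\tau=a+by$ with $a,b\in K$ and $b\ne0$. The characteristic polynomial of $\tau$ over $K$ is $(Z-e_1)(Z-e_2)\in F[Z]$. We factor it in expected $O(\log q)$ operations in $F$. The roots of $W$ are $(e_i-a)/b$. ∎

**Lemma 6** ([Sh]). *Given $u\in K$, there is a fast algorithm for its minimal polynomial $h$ over $F$. Given also $a\in F(u)$, there is a fast algorithm for the polynomial $r\in F[Z]$ with $\deg r<\deg h$ and $r(u)=a$.*

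*Proof.* Let $\lambda:K\to F$ extract the constant coefficient. For $a\in K$ put
$$G_a(Z)=\sum_{i\ge0}\lambda(au^i)Z^{-i-1}.$$
Since $h(u)=0$, the product $N_a=hG_a$ is a polynomial of degree less than $\deg h$. Since $\lambda(1)=1$, we have $N_1\neq0$, so $N_1$ is coprime to the irreducible polynomial $h$. One power projection and a rational reconstruction therefore give $h$ and $N_1$.

The series $G_{r(u)}$ differs from $rG_1$ by a polynomial. Hence
$$N_{r(u)}\equiv rN_1\pmod h.$$
Applied with $\alpha$ and $f$ in place of $u$ and $h$, this congruence gives the linear form $b\mapsto\lambda(ab)$ on the power basis in $\tilde O(n)$ operations. A second power projection then gives $N_a$, and $r=N_aN_1^{-1}\bmod h$. ∎

### Enlarging the base field

Theorem 1 is trivial for $n=1$ and follows from Lemma 5 for $n=2$.

Suppose that $n\ge3$ and $q<n^{16}$. By Chebyshev's estimates, there is a constant $C\ge16$ such that the product of the primes between $C\log_2n$ and $2C\log_2n$ exceeds $n$. Choose such a prime $k$ not dividing $n$, and put $F'=\mathbb F_{q^k}$. Then
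$$\#F'\ge n^{16},\qquad \log\#F'=O(\log^2n).$$
Constructing $F'$, performing an operation in it, and converting an element between its representations over $F$ and over $\mathbb F_p$ each take expected time $(\log n)^{O(1)}$.

Since $\gcd(k,n)=1$, both $f$ and $g$ remain irreducible over $F'$. The polynomial $f$ already splits in $F[X]/(g)$, so any root of $f$ in $F'[X]/(g)$ lies in $F[X]/(g)$. It therefore suffices to prove Theorem 1 when
$$n\ge3\quad\text{and}\quad q\ge n^{16}.\tag{1}$$
We assume (1) in Sections 3 and 4.

### Random points

Let $E/F$ be an elliptic curve and assume (1). Choose an abscissa in $K$ uniformly. If the Weierstrass equation in the ordinate is separable and splits, choose one of its two roots at random, using Lemma 5. Otherwise repeat.

By Hasse's bound, the expected number of trials is $O(1)$. This gives a fast algorithm for sampling uniformly from $\{R\in E(K):2R\ne O\}$. We call the result a *random point* of $E(K)$. In the same way, a random point of $E(F)$ costs $O(\log q)$ operations in $F$.

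## 3. The precomputation

Call an elliptic curve $E/F$ **suitable** if $\#E(F)=nc$ with $\gcd(n,c)=1$, and $E(F)$ contains a point $T$ of order $n$. In that case
$$E(F)=\langle T\rangle\oplus B\quad\text{with }\#B=c,\qquad cE(F)=\langle T\rangle.\tag{2}$$

**Proposition 7.** *A suitable curve, with its order and a point $T$ of order $n$, can be found in $O(n^{1+\varepsilon}(\log q)^{5+\varepsilon})$ bit operations.*

As in [CL13], we try random curves and use the estimates of Howe. Let $\varphi$ and $\mu$ be the Euler and Möbius functions. Let $\nu(N)$ be the number of primes dividing $N$, and put $\psi(N)=N\prod_{\ell\mid N}(1+1/\ell)$, where $\ell$ runs over primes. Write $\sum'_E$ for a sum over $F$-isomorphism classes of elliptic curves, each weighted by $1/\#\operatorname{Aut}_F(E)$.

For $m\mid\gcd(N,q-1)$, fix a primitive $m$-th root of unity $\zeta_m\in F$. Let $y_E(m,N)$ be the number of pairs $(P,Q)\in E(F)^2$ such that $P$ has order $m$, $Q$ has order $N$, and the Weil pairing $e_m(P,(N/m)Q)$ equals $\zeta_m$. Howe proves, for all $q$ and $N$, including $p\mid N$, that
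$$\Big|\sum\nolimits'_E y_E(m,N)-q\Big|\le1.3\,m\,\varphi(N)\psi(N)\sqrt q.\tag{3}$$
More precisely, [H, Corollary 3.4] gives this estimate for the number of $\overline F$-isomorphism classes of such triples $(E,P,Q)$. That number equals our weighted sum by [H, Proposition 2.3] and the orbit–stabilizer formula.

*Proof of Proposition 7.* If $E[m]\not\subset E(F)$, then $y_E(m,N)=0$. Otherwise $y_E(m,N)$ is $m$ times the number of rational points of order $N$. For a prime $\ell\nmid q-1$, the group $E(F)[\ell]$ is always cyclic. Therefore
$$\sum_{m\mid\gcd(N,q-1)}\frac{\mu(m)}m\,y_E(m,N)=\begin{cases}\varphi(N)&\text{if }E(F)[N]\cong\mathbb Z/N,\\0&\text{otherwise.}\end{cases}$$
Let $M(N)$ be the weighted number of curves with $E(F)[N]\cong\mathbb Z/N$, and put $\delta(N)=\prod_{\ell\mid\gcd(N,q-1)}(1-1/\ell)$. By (3),
$$\Big|M(N)-\frac{q\,\delta(N)}{\varphi(N)}\Big|\le1.3\cdot2^{\nu(N)}\psi(N)\sqrt q.$$

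By inclusion–exclusion, the weighted number of suitable curves is $\sum_{d\mid n}\mu(d)M(nd)$. For $d\mid n$ we have
$$\varphi(nd)=d\varphi(n),\quad\psi(nd)=d\psi(n),\quad\delta(nd)=\delta(n),\quad\nu(nd)=\nu(n).$$
The main terms thus add up to
$$\frac{q\,\delta(n)}{\varphi(n)}\sum_{d\mid n}\frac{\mu(d)}d=\frac{q\,\delta(n)}n\ge\frac{q\,\varphi(n)}{n^2}.$$
Since $\sum_{d\mid n}|\mu(d)|\,d\le\psi(n)\le n^2$ and $2^{\nu(n)}\le n$, the errors add up to at most $1.3\,n^5\sqrt q$. By (1), this is at most $q/(2n^2)$. So the weighted number of suitable curves is at least $q\varphi(n)/(2n^2)$.

Among the $q^5$ Weierstrass equations over $F$, exactly $(q-1)q^3/\#\operatorname{Aut}_F(E)$ define a given class $E$. A uniformly random equation therefore defines a suitable curve with probability at least $\varphi(n)/(4n^2)$.

One trial of the algorithm is as follows.

1. Choose a random equation, and reject it if it is singular.
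2. Compute $\#E(F)$ by Schoof's algorithm [Sc]. With fast arithmetic this takes $O((\log q)^{5+\varepsilon})$ bit operations.
3. Check that $\#E(F)=nc$ with $\gcd(n,c)=1$.
4. Choose a random point $U\in E(F)$, and accept if $T=cU$ has order exactly $n$.

An accepted curve is suitable. On a suitable curve, (2) shows that a fraction $\varphi(n)/n$ of all points $U$ pass step 4. None of these is $2$-torsion, because $n\ge3$. So a trial succeeds with probability at least $\varphi(n)^2/(4n^3)$. Since $n/\varphi(n)=O(\log n)$, the expected number of trials is $O(n\log^2n)$. ∎

## 4. Inverting the Lang map

Fix a suitable curve $E$ and a point $T\in E(F)$ of order $n$. Write $\#E(F)=nc=q+1-t$. The Frobenius endomorphism $\pi$ satisfies $\pi^2-t\pi+q=0$, and it acts on $E(K)$ by applying $\sigma$ to coordinates. Define the endomorphisms
$$S_k=\sum_{i=0}^{k-1}\pi^i,\qquad D_k=\sum_{i=0}^{k-1}i\,\pi^i.$$

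**Lemma 8.** *For $R\in E(K)$, the point $P_0=(t-1-\pi-cD_n)R$ satisfies*
$$(\pi-1)P_0=c\,S_nR.$$

*Proof.* The characteristic equation gives
$$(\pi-1)(t-1-\pi)=t\pi-\pi^2-t+1=q+1-t=nc.$$
Telescoping gives $(\pi-1)D_n=(n-1)\pi^n+1-S_n$. Since $\pi^nR=R$, it follows that $(\pi-1)D_nR=nR-S_nR$. Hence
$$(\pi-1)P_0=ncR-c(nR-S_nR)=c\,S_nR.\qquad∎$$

**Lemma 9.** *The homomorphism $S_n:E(K)\to E(F)$ is surjective. There is a fast algorithm that computes $S_nR$ and $D_nR$ from $R\in E(K)$.*

*Proof.* We have $(\pi-1)S_n=\pi^n-1\ne0$. So $S_n$ maps $E(K)$ into $E(F)$. It is also a nonzero isogeny, and hence is surjective on $E(\overline F)$. If $S_nR=U\in E(F)$, then $(\pi^n-1)R=(\pi-1)U=O$, so $R\in E(K)$. This proves surjectivity.

For the computation, use
$$S_{a+b}=S_a+\pi^aS_b,\qquad D_{a+b}=D_a+\pi^a(D_b+aS_b).$$
Maintain the triple $(\sigma^k\alpha,\,S_kR,\,D_kR)$ along the binary addition chain from $1$ to $n$. The initial triple is $(\sigma\alpha,R,O)$. Each of the $O(\log n)$ steps takes $O(1)$ modular compositions and $O(\log n)$ additions in $E(K)$. An addition costs $\tilde O(n)$ operations in $F$. ∎

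Now define
$$\Omega=\{P\in E(\overline F):\ \pi P=P+T,\ \ n^2P=O\}.$$
This set depends only on $(E,T)$.

**Lemma 10.**

1. *If $\pi P=P+T$, then the abscissa $x(P)$ has degree exactly $n$ over $F$.*
2. *Any two points of $\Omega$ are conjugate over $F$.*

*Proof.* (1) We have $P\ne O$ and $\pi^iP=P+iT$. In particular $\pi^nP=P$. Suppose that $\sigma^i$ fixes $x(P)$ for some $0<i<n$. Then $P+iT=\pm P$. The plus sign is impossible because $T$ has order $n$. The minus sign gives $2P=-iT\in E(F)$, so $2T=(\pi-1)(2P)=O$. This contradicts $n\ge3$.

(2) If $P,P'\in\Omega$, then $P'-P$ is fixed by $\pi$ and killed by $n^2$. By (2), it equals $iT$ for some $i$. Thus $P'=P+iT=\pi^iP$. ∎

**Algorithm.** The input is $K$, together with $E,T,c,t$.

1. Choose a random point $R\in E(K)$. Compute $S_nR$ and $D_nR$.
2. By listing the multiples of $T$, find $j$ with $cS_nR=jT$. If $\gcd(j,n)\ne1$, return to step 1.
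3. Compute $P_0=(t-1)R-\pi R-cD_nR$.
4. Find $0<e<n$ with $ecj\equiv1\pmod n$. Output $P=ecP_0$.

**Proposition 11.** *This algorithm is fast, and its output lies in $\Omega$.*

*Proof.* By (2) and Lemma 9, the map $R\mapsto cS_nR$ is a homomorphism from $E(K)$ onto $\langle T\rangle$. So $j$ exists, and it is a unit modulo $n$ for a fraction $\varphi(n)/n$ of all $R$. None of those $R$ is $2$-torsion. The expected number of passes is therefore at most $n/\varphi(n)=O(\log n)$.

Step 1 is fast by Lemmas 5 and 9. Step 2 takes $O(n+\log q)$ additions in $E(F)$. Steps 3 and 4 take $O(\log q)$ operations in $K$, because the scalars have $O(\log q)$ bits.

By Lemma 8, $(\pi-1)P_0=jT$. Hence $(\pi-1)P=ecjT=T$. Also $(\pi-1)(nP_0)=O$, so $nP_0$ lies in $E(F)$ and is killed by $nc$. Therefore $n^2P=e\cdot nc\cdot nP_0=O$. ∎

**Proof of Theorem 1.** We may assume (1). The precomputation is Proposition 7, preceded if necessary by the construction of $F'$.

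Let $L=F[X]/(g)$. Run the algorithm in $K$ and in $L$ with the same $(E,T)$. Let $u\in K$ and $u'\in L$ be the abscissas of the two outputs.

Embed $K$ and $L$ in $\overline F$ over $F$ in any way. By Lemma 10 and Proposition 11, $u$ and $u'$ have the same minimal polynomial, of degree $n$. So $u\mapsto u'$ defines an $F$-isomorphism $K\to L$.

Use Lemma 6 to find $r\in F[Z]$ with $r(u)=\alpha$. Then $r(u')$ is a root of $f$ in $L$, and it costs one modular composition. Everything after the precomputation is fast. ∎

## 5. Roots of arbitrary polynomials over $F$

**Proof of Theorem 2.** Compute $H_1=\gcd(H,Y^{q^n}-Y)$, obtaining $Y^{q^n}\bmod H$ by doubling. If $H_1=1$, there is no root in $K$.

Otherwise set $d=n$. As long as some prime $\ell\mid d$ satisfies $\gcd(H_1,Y^{q^{d/\ell}}-Y)\ne1$, replace $H_1$ by this gcd and $d$ by $d/\ell$. This takes $O(\log^2 2n)$ gcds, each preceded by $O(\log 2n)$ compositions modulo $H$. At the end, $H_1$ is nonconstant and squarefree, and all its irreducible factors have degree exactly $d$.

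Find one such factor $H_2$ by equal-degree factorization. This takes $O(m^{1+\varepsilon}(\log q)^{2+\varepsilon})$ bit operations [GS, KU].

Next choose $a\in K$ uniformly and compute $u=\sum_{i<n/d}\sigma^{di}a$ by doubling. The element $u$ is uniform in the subfield of degree $d$, so it generates that subfield with probability at least $1/2$. Compute its minimal polynomial $h$ by Lemma 6, and repeat until $\deg h=d$.

Theorem 1 in degree $d$ gives $r\in F[Z]$ with $H_2(r)\equiv0\pmod h$. Then $r(u)\in K$ is a root of $H$. ∎

## 6. Normal bases

Put $\Lambda=F[Z]/(Z^n-1)$, and make $K$ a $\Lambda$-module by letting $Z$ act as $\sigma$. Write $\operatorname{Tr}$ for the trace from $K$ to $F$.

We construct a module isomorphism $\Lambda\to K$ that is fast in both directions. The normal element is of the type introduced by Couveignes and Lercier [CL09]. Proposition 11 lets us locate it inside an arbitrarily presented field.

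**Proposition 12.** *Assume (1), and let $(E,T)$ be given as in Section 4. There is a fast algorithm that finds a normal element $\theta\in K$ for which the maps*
$$\Psi:\Lambda\to K,\quad\gamma\mapsto\gamma(\sigma)\theta,\qquad\qquad\Gamma:K\to\Lambda,\quad a\mapsto\sum_{i=0}^{n-1}\operatorname{Tr}(a\,\sigma^i\theta)Z^i,$$
*and $\Psi^{-1}$ all have fast algorithms.*

*Proof.* **Step 1: the evaluation point.** Compute $P\in\Omega$ with coordinates in $K$. Choose $U\in E(F)$ with $nU\ne O$. Only $n$ rational points fail this condition, so $O(1)$ random trials suffice. Put $Q=P+U=(u,v)$.

Then $\pi Q=Q+T$. Moreover $nQ\ne O$: in the decomposition (2), $nP$ lies in $\langle T\rangle$ and $nU$ is a nonzero element of $B$.

By Lemma 10, $u$ generates $K$. Let $h$ be its minimal polynomial. Lemma 6 and modular composition give fast conversions between the power bases of $\alpha$ and $u$. In the rest of the proof we use the power basis of $u$.

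**Step 2: a space of functions.** Let $V\subset F(E)$ be the space of functions with at most simple poles at the points of $\langle T\rangle$ and no other poles. By Riemann–Roch, $\dim_FV=n$. Since $Q\notin E(F)$, evaluation at $Q$ defines a linear map $V\to K$.

Suppose a nonzero $\rho\in V$ vanishes at $Q$. Then it vanishes at all $n$ conjugates $Q+iT$, and so
$$\operatorname{div}\rho=\sum_{i=0}^{n-1}[Q+iT]-\sum_{i=0}^{n-1}[iT].$$
A principal divisor sums to $O$ in $E$, so $nQ=O$, a contradiction. Hence evaluation at $Q$ is an isomorphism $V\to K$.

**Step 3: a normal element.** Since $T\ne-T$, the function
$$s=\frac{y-y(-T)}{x-x(T)}$$
has simple poles at $O$ and $T$ and no others. Define $s_i(W)=s(W+iT)$. Its poles are $-iT$ and $(1-i)T$, and $s_i(Q)=\sigma^i(s(Q))$.

In the list $1,s_0,\dots,s_{n-2}$, each $s_i$ has a pole at $-iT$, where all earlier functions are regular. The list is therefore a basis of $V$. By Step 2, the element $1$ and the conjugates of $s(Q)$ together span $K$.

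The trace is not identically zero, so $\operatorname{Tr}(1)$ and $\operatorname{Tr}(s(Q))$ are not both zero. Choose $\eta\in\{0,1\}$ so that $\theta=s(Q)+\eta$ has nonzero trace. The span of the conjugates of $\theta$ contains $\operatorname{Tr}\theta$, hence $1$, hence every $s_i(Q)$. Thus $\theta$ is normal.

**Step 4: short formulas for the conjugates.** Let $\Xi_i\subset F$ be the set of abscissas of the affine poles of $s_i$, and put $k_i=\#\Xi_i\le2$. The function $s_i\prod_{\xi\in\Xi_i}(x-\xi)$ is regular away from $O$, and its pole at $O$ has order at most $2k_i+1$. So it equals $A_i(x)+B_i(x)y$ for polynomials with $\deg A_i\le k_i$ and $\deg B_i\le k_i-1$.

Taking partial fractions and evaluating at $Q$ gives
$$\sigma^i\theta=a_i+\sum_{\xi\in\Xi_i}\frac{a_{i\xi}+b_{i\xi}\,v}{u-\xi},\qquad a_i,a_{i\xi},b_{i\xi}\in F.\tag{4}$$
Given $iT$, we find these coefficients by substituting the addition law into $s$ and simplifying in $F(x)\oplus F(x)y$. All degrees involved are bounded by an absolute constant. So all $n$ formulas together cost $O(n)$ operations in $F$.

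**Step 5: computing $\Psi$.** By (4), $\Psi(\gamma)$ has the form $\kappa+\rho_1(u)+v\rho_2(u)$. Here $\kappa\in F$, and each $\rho_j$ is a sum of at most $2n$ fractions of the form $b/(X-\xi)$ with $b,\xi\in F$.

Add these fractions along a balanced binary tree, reduce numerators and denominators modulo $h$, and divide. The denominators do not vanish at $u$, because their roots lie in $F$. The cost is $\tilde O(n)$.

**Step 6: computing $\Gamma$.** For $a=r(u)$, Lagrange interpolation at the roots of $h$ gives
$$\sum_{j=0}^{n-1}\frac{\sigma^ja}{X-\sigma^ju}=\frac{(rh'\bmod h)(X)}{h(X)}.\tag{5}$$
The value of (5) at $X=\xi\in F$ is $-\operatorname{Tr}(a/(u-\xi))$. The coefficient of $X^{n-1}$ in the numerator is $\operatorname{Tr}(a)$.

Apply this to $a$ and to $av$, and use multipoint evaluation on $\bigcup_i\Xi_i$. Formula (4) then gives all the traces $\operatorname{Tr}(a\,\sigma^i\theta)$. The cost is $\tilde O(n)$.

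**Step 7: computing $\Psi^{-1}$.** Invariance of the trace gives $\Gamma(\sigma a)=Z\,\Gamma(a)$. Hence
$$\Gamma(\Psi(\gamma))=\gamma\,\Gamma(\theta).$$
Both $\Psi$ and $\Gamma$ are bijective, because $\theta$ is normal and the trace form is nondegenerate. So $\Gamma(\theta)$ is a unit of $\Lambda$, and $\Psi^{-1}(a)=\Gamma(a)\,\Gamma(\theta)^{-1}$. ∎

**Proof of Theorem 3.** For $n\le2$, all five tasks are linear algebra of bounded size once $\sigma\alpha$ is known. Suppose next that (1) holds.

1. The required element is $\Psi(\gamma\,\Psi^{-1}(a))$, where $\gamma=\sum_i\gamma_iZ^i$.

2. First find $b\in K$ with $\lambda=\operatorname{Tr}(b\,\cdot)$. Write $b=r(\alpha)$. Formula (5), for $\alpha$ and $f$, reads
$$\sum_{j\ge0}\lambda(\alpha^j)X^{-j-1}=\frac{rf'\bmod f}{f}.$$
The $n$ given values of $\lambda$ determine the numerator, and hence $r$, in $\tilde O(n)$ operations. If $\Psi^{-1}(a)=\sum_j\gamma_jZ^j$, then
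$$\lambda(\sigma^ia)=\sum_j\gamma_j\operatorname{Tr}(b\,\sigma^{i+j}\theta).$$
These numbers are the coefficients of $\Gamma(b)\sum_j\gamma_jZ^{-j}\in\Lambda$.

3. The element $a$ is normal if and only if $\Psi^{-1}(a)$ is a unit of $\Lambda$. One gcd decides this.

4. The coordinates are the coefficients of $\Psi^{-1}(b)/\Psi^{-1}(a)$.

5. Output $\theta$.

Finally, suppose that $n\ge3$ and $q<n^{16}$. Take $F'=\mathbb F_{q^k}$ as in Section 2, and put $K'=K\otimes_FF'$. The Frobenius of $K'/F'$ restricts to $\sigma^k$ on $K$, and $i\mapsto ki$ permutes $\mathbb Z/n$. Elements of $K$ are independent over $F$ exactly when they are independent over $F'$.

So, after permuting indices and extending $\lambda$ linearly, tasks 1–4 for $K/F$ are instances of the same tasks for $K'/F'$. For task 5, a uniformly random element of $K$ is normal with probability $\Omega(1/\log n)$ [GGi]. We sample elements and test them by task 3. ∎

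## 7. Small characteristic

**Proof of Theorem 4.** The fields $K$ and $L=F[X]/(g)$ have degree $nw$ over $\mathbb F_p$. Each is presented as a quotient of $\mathbb F_p[z,X]$ by a triangular pair of polynomials. Poteaux and Schost [PS] show that, in such an algebra, two operations take $O((nw\log p)^{1+\varepsilon})$ bit operations:

- evaluating a polynomial over $\mathbb F_p$ of degree $O(nw)$ at an element;
- computing $O(nw)$ power projections of an element.

With these routines, the proof of Lemma 6 applies over $\mathbb F_p$. The form $b\mapsto\lambda(ab)$ needed there is computed by applying the univariate procedure first in $X$ and then in $z$.

A random element generates $K$ over $\mathbb F_p$ with probability at least $1/2$. Within the same bound we thus obtain a univariate presentation of $K$ over $\mathbb F_p$, with conversions in both directions. Do the same for $L$.

Theorem 1 over $\mathbb F_p$, in degree $nw$, now gives an $\mathbb F_p$-isomorphism $\iota:K\to L$. Its restriction to $F$ is $a\mapsto a^{p^i}$ for some $0\le i<w$.

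To find $i$, apply Theorem 3 to $F/\mathbb F_p$. Find a normal element $\theta\in F$, and compute the coordinates of $\iota(\theta)$ in its normal basis. They form the $i$-th unit vector.

The map $a\mapsto\iota(a)^{p^{nw-i}}$ is then an $F$-isomorphism $K\to L$. Its value at $\alpha$ is a root of $f$, which we compute by doubling in the univariate presentation of $L$. The total cost is
$$O\big((nw)^{1+\varepsilon}(\log p)^{5+\varepsilon}\big)=O\big((n\log q)^{1+\varepsilon}(\log p)^4\big).\qquad∎$$
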